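\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{nonsec}[equation]{}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\Sn}{{\overline{\mathbb{R}}{}^n}}
\newcommand{\cB}{\overline{B}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[On removable sets for quasiconformal immersions]
{On removable sets for quasiconformal immersions\\ and the global homeomorphism theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq3$ every closed set of Hausdorff dimension less than $c(n)K^{1/(1-n)}$ is removable for locally injective $K$-quasimeromorphic mappings. No boundedness or growth condition is imposed, and the order in $K$ is sharp. In particular, Zorich's global homeomorphism theorem holds outside every closed set of Hausdorff dimension zero. We also extend the Gromov--Zorich theorem to a conformally invariant class that includes non-parabolic manifolds.
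\end{abstract}

\maketitle

\section{Introduction}

A continuous mapping between Riemannian $n$-manifolds is a \emph{$K$-quasiconformal immersion} if every point has a neighborhood on which it is a $K$-quasiconformal homeomorphism. Throughout the paper $n\geq3$. We call a relatively closed subset $E$ of an open set $U\subset\Rn$ \emph{$K$-removable} if every $K$-quasiconformal immersion $U\setminus E\to\Sn$ extends to a $K$-quasiconformal immersion $U\to\Sn$.

Removability is closely tied to the rigidity of conformally invariant metrics. Ferrand, Martin and Vuorinen \cite{fmv} conjectured that the isometries of Ferrand's invariant $\lambda_D$ are conformal. Kl\'en, Vuorinen and Zhang \cite{kvz} showed that they are quasiconformal, and settled the case of the punctured space after removing the puncture. Zhang \cite{zh} has recently proved the full conjecture. Hence, by Liouville's theorem, a local $\lambda$-isometry of any domain extends to a homeomorphism of $\Sn$. We ask how much of this rigidity survives for locally quasiconformal mappings.

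The basic result is Zorich's theorem \cite{z1}, conjectured by Lavrent'ev: a quasiconformal immersion $\Rn\to\Rn$ is a homeomorphism. Isolated points are removable \cite{am,z2}, and there is a universal radius of injectivity \cite{mrv,ms}. By the Gromov--Zorich theorem \cite{gr,z3,hp}, a quasiconformal immersion of a conformally parabolic manifold into a simply connected manifold is injective. For $\Sn\setminus E$, parabolicity means that $E$ has conformal capacity zero. Zorich has asked which larger sets are removable, taking a segment as the model case; see \cite{z2,z4,z6}, and also \cite{da,z5}.

The classical proofs use the fact that the curves tending to the singular set form a family of modulus zero. This fails for every set of positive Hausdorff dimension, and for some sets of dimension zero. Removability theorems for sets of small positive dimension are known for \emph{bounded} quasiregular mappings \cite{iw,jv}, but they say nothing about a mapping that covers the sphere infinitely often near $E$. We show that for immersions no such hypothesis is needed.

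\begin{theorem}\label{main}
There is a constant $c=c(n)\in(0,1)$ with the following property. Let $K\geq1$ and $d=cK^{1/(1-n)}$. Then every relatively closed subset $E$ of an open set $U\subset\Rn$ with $\Ha^d(E)=0$ is $K$-removable.

In particular, if $E\subset\Sn$ is closed and $\Ha^d(E)=0$, then every $K$-quasiconformal immersion $\Sn\setminus E\to\Sn$ extends to a $K$-quasiconformal homeomorphism of $\Sn$. For sets of Hausdorff dimension zero these statements hold for all $K$.
\end{theorem}

The dependence on $K$ is the right one, even for subsets of a segment.

\begin{theorem}\label{sharp}
There are constants $C$ and $K_0$, depending only on $n$, such that for every $K\geq K_0$ there are a compact subset $E$ of a line with $\dim_HE\leq CK^{1/(1-n)}$ and a $K$-quasiconformal immersion $\Sn\setminus E\to\Sn$ which is not injective.
\end{theorem}

Thus the critical dimension, both for removability and for the global homeomorphism theorem, is comparable to $K^{1/(1-n)}$. We do not determine the best constants.

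The hypothesis of Theorem \ref{main} has a conformally invariant form. For disjoint subsets $F,V$ of a Riemannian $n$-manifold $M$, put
$$
\operatorname{mod}(F,V)=\Big(\omega\Big/\inf_u\int_M|\nabla u|^n\Big)^{1/(n-1)},
$$
where $\omega$ is the area of $S^{n-1}$ and $u$ runs over the locally Lipschitz functions with $u|F=0$ and $u|V=1$. We say that $M$ has \emph{$d$-null ends} if, for every compact $F\subset M$ and every $\eta>0$, there are finitely many pairwise disjoint open sets $V_i\subset M\setminus F$ such that $M\setminus\bigcup V_i$ is compact and
$$
\sum_i\exp\big(-d\operatorname{mod}(F,V_i)\big)<\eta .
$$
A parabolic manifold satisfies this for every $d>0$ with a single set $V_i$. The next result therefore extends the injectivity theorem of Gromov and Zorich.

\begin{theorem}\label{manifold}
Let $M$ and $N$ be connected Riemannian $n$-manifolds. Suppose that $N$ is simply connected and that $M$ has $d$-null ends, where $d=cK^{1/(1-n)}$. Then every $K$-quasiconformal immersion $f:M\to N$ is injective, and $\Ha^1(N\setminus f(M))=0$.
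\end{theorem}

Like Zorich, we continue a branch of the inverse mapping. Instead of following it along individual curves, we continue it from ball to ball, allowing it to be undefined on a small part of each ball. An obstruction at one scale forces an obstruction at a smaller scale, and there is enough choice to avoid any prescribed set of small Hausdorff content. On the other hand, an energy estimate shows that sequences of obstructions can converge only to points of such a set.

\section{Notation and preliminaries}

We write $B(x,r)$ and $\cB(x,r)$ for open and closed Euclidean balls, $B(r)=B(0,r)$, and $r(B)$ for the radius of a ball $B$. The symbol $\Ha^d$ denotes Hausdorff measure. For quasiconformal and quasiregular mappings we refer to \cite{va,ri}. We fix three absolute constants by
$$
\theta=10^{-3},\qquad \tau=10^{-10},\qquad \tau^s=1/2 .
$$

\begin{nonsec}{\bf Sections.}\label{sections}
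Let $f:W\to\Rn$ be a $K$-quasiconformal immersion of a Riemannian manifold. A \emph{section} is a continuous mapping $g:\Omega_g\to W$ of an open set, not necessarily connected, such that $f\circ g=\mathrm{id}$. We use the same term for other targets. Two sections that agree at a point agree on every connected set which contains that point and on which both are defined.

A section is injective and locally $K$-quasiconformal. So if $u$ is locally Lipschitz on $W$ and $S\subset\Omega_g$ is a Borel set, then
\begin{equation}\label{energy}
\int_S|\nabla(u\circ g)|^n\leq K\int_{f^{-1}(S)}|\nabla u|^n .
\end{equation}
We shall combine this with Gehring's oscillation inequality \cite{ge}. If $I\subset(0,\infty)$ is open and $v$ is a continuous $W^{1,n}_{\rm loc}$ function on $S=\{z:|z-x|\in I\}$, then
\begin{equation}\label{gehring}
\int_I\Big(\osc_{\partial B(x,\rho)}v\Big)^n\frac{d\rho}{\rho}\leq C(n)\int_S|\nabla v|^n .
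\end{equation}

If $Z$ is relatively closed in a ball $B$ and $\Ha^1(Z)=0$, then $B\setminus Z$ is connected, and a bounded $K$-quasiconformal embedding $g:B\setminus Z\to\Rn$ extends to a $K$-quasiconformal embedding of $B$. Indeed, $|Dg|\in L^n$ and almost every line misses $Z$, so $g\in W^{1,n}(B)$. By Reshetnyak's theorem $g$ has a continuous open extension, and a continuous open mapping that is injective on a dense open set is injective.
\end{nonsec}

\begin{nonsec}{\bf Lifting.}\label{lifting}
For a local homeomorphism between Hausdorff spaces, a lift of a path is determined by its initial point. In a continuous family of compact paths with continuously chosen initial lifts, the liftable paths form an open subfamily, and their lifts vary continuously.

It follows that a continuous mapping of $S^k$, $k\geq2$, lifts as soon as all meridians from one pole lift with a common initial point. For the endpoints of these lifts form a continuous image of the connected set $S^{k-1}$ in a discrete fiber, and so they coincide.
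\end{nonsec}

Two intersecting closed balls lie in a closed ball whose radius is the sum of their radii. By repeating this we can \emph{merge} any finite family of balls into a family of disjoint closed balls. Each new ball contains a group of the old ones, and its radius is the sum of their radii.

The next covering lemma is a variant of H.~Cartan's lemma.

\begin{lemma}\label{cartan}
Let $\mathcal B$ be a countable family of open balls, let $b,q,\rho_0>0$ and $P\geq1$, and put
$m(S)=b\sum\{r(B)^q:B\in\mathcal B,\ B\cap S\neq\emptyset\}$.
The set of points $z$ with $m(\cB(z,P\rho))\geq\rho^q$ for some $\rho\in(0,\rho_0]$ is covered by open balls of radii $3Pr(B)$, $B\in\mathcal B$, together with open balls of radii $16P\rho_k$, where $\rho_k\leq\rho_0$ and $\sum\rho_k^q\leq m(\Rn)$.
\end{lemma}

\begin{proof}
If a ball $B\in\mathcal B$ with $r(B)\geq\rho$ meets $\cB(z,P\rho)$, then $z$ lies in the concentric ball of radius $3Pr(B)$. Otherwise all members of $\mathcal B$ that meet $\cB(z,P\rho)$ lie in $\cB(z,3P\rho)$. Apply the $5r$-covering theorem to the latter balls.
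\end{proof}

For a section $g$, let $\Delta(g;y,t)$ be the infimum of the sums of the radii of countable families of open balls covering the compact set $\cB(y,t)\setminus\Omega_g$.

\begin{lemma}\label{agree}
Let $g_1,g_2$ be sections. Suppose that $\cB(y,t)\setminus(\Omega_{g_1}\cap\Omega_{g_2})$ is covered by finitely many balls of total radius less than $t/50$, and let $Z$ be the union of the merged balls. Then $B(y,t)\setminus Z$ is connected, and $g_1=g_2$ either everywhere or nowhere on this set.
\end{lemma}

\begin{proof}
Join two points of $B(y,t)\setminus Z$ by a segment. Enlarge the merged balls slightly, keeping them disjoint and away from the two points. The intersection of a sphere with $B(y,t)$ is connected, so each part of the segment inside an enlarged ball can be replaced by an arc on its boundary within $B(y,t)$. The last assertion follows from \ref{sections}.
\end{proof}

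\begin{nonsec}{\bf The space of sheets.}\label{sheets}
Suppose that $\Delta(g_i;y,t)<t/100$ for $i=1,2$. By Lemma \ref{agree}, the proportion of the volume of $B(y,t)$ on which $g_1=g_2$ is either greater than $1-50^{-n}$ or less than $50^{-n}$. In the first case we call $g_1$ and $g_2$ \emph{equivalent in $B(y,t)$}. This is an equivalence relation.

Let $\mathbb H=\Rn\times(0,\infty)$, with its hyperbolic metric. A section $g$ is \emph{good} at $b=(y,t)\in\mathbb H$ if $\Delta(g;y,t)<\theta t$. By compactness this is an open condition on $b$. A \emph{sheet} over $b$ is an equivalence class $[g]_b$, in $B(y,t)$, of sections that are good at $b$. We give the set $\mathcal S$ of all sheets the topology generated by the sets $\{[g]_b:b\in O\}$, where $O$ is open and $g$ is good on $O$.

The proportion above depends continuously on $b$. Hence, in the set where two sections are both good, the points at which they define the same sheet form an open and closed subset. Therefore $\mathcal S$ is Hausdorff and the projection $\mathcal S\to\mathbb H$ is a local homeomorphism. Lifts of paths in $\mathbb H$ refer to this projection.

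A sheet over $(y,t)$ is a \emph{state} if it has a representative $g$ with $\Delta(g;y,t)<\theta^2t$. A state is \emph{free} if it has a representative $g$ with
\begin{equation}\label{free}
\Delta(g;y,3t)<\theta^2t/2,
\end{equation}
and \emph{critical} otherwise. Finally, a lift of a path in $\mathbb H$ tending to a boundary point $(z,0)$ is \emph{regular} if it is eventually of the form $[\psi]_b$, where $\psi$ is a section defined in a neighborhood of $z$. The point $\psi(z)$ does not depend on the choice of $\psi$, and we call it the \emph{value} of the lift.
\end{nonsec}

\begin{lemma}\label{continue}
{\rm(a)} Let a state be given over the initial point of a compact or half-open path in $\mathbb H$. Then either the whole path lifts to a path of states, or an initial part of it has a lift ending at a critical state.

{\rm(b)} Let $O\subset\Rn$ be open, and let $\sigma(z)$ be a sheet over $(z,t)$ depending continuously on $z\in O$. Let $G$ be the set of $z\in O$ for which the vertical ray descending from $(z,t)$ has a regular lift starting at $\sigma(z)$. Then $G$ is open, and the values of these lifts form a section on $G$.
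\end{lemma}

\begin{proof}
(a) A section satisfying \eqref{free} defines a state over every $(y',t')$ with $|y'-y|\leq t$ and $t/2\leq t'\leq2t$. Divide the path into successive arcs, each contained in this neighborhood of its initial point. The arcs can be lifted one after another until a critical state occurs.

(b) Let $z\in G$. Choose $\rho<t$ so small that the lift is given by $\psi$ at heights at most $\rho$ and $\cB(z,2\rho)\subset\Omega_\psi$. By \ref{lifting}, for $z'$ near $z$ the segment from $(z',t)$ to $(z',\rho)$ lifts from $\sigma(z')$ and ends at $[\psi]_{(z',\rho)}$. Then $\psi$ lifts the rest of the ray, and the value is $\psi(z')$.
\end{proof}

\section{Proof of main theorems}

Theorems \ref{main} and \ref{manifold} both follow from a result on the existence of sections.

\begin{proposition}\label{key}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $M$ have $d$-null ends, where $d=c_0K^{1/(1-n)}$, and let $W\subset M$ be open. Let $f:W\to B(20)$ be a $K$-quasiconformal immersion such that $f^{-1}(\cB(15))$ is closed in $M$, and let $f(p)=0$. Then there is a section $g$ with $g(0)=p$ and $\Ha^1(B(1)\setminus\Omega_g)=0$.
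\end{proposition}

We keep these hypotheses until the proposition is proved. The constant $c_0$ will be chosen in Lemma \ref{regular}. Fix $t_0\in(0,1)$ and a section $g_0$ on a neighborhood of $\cB(t_0)$ with $g_0(0)=p$. Put $\ell=1+\log(1/(\tau t_0))$.

\begin{nonsec}{\bf Admissible paths.}\label{paths}
A \emph{step} from $(y,t)\in\mathbb H$ consists of two parts. The first is a path of Euclidean length at most $40t$ in $\cB(y,12t)\times[\tau t,t]$ from $(y,t)$ to a point $(y',\tau t)$. The second is the vertical segment down to a point $(y',t')$ with $0\leq t'\leq\tau t$. If $t'=0$, the endpoint is omitted.

An \emph{admissible path} consists of an initial path from $(0,t_0)$ in $\cB(1)\times(0,1]$ of hyperbolic length at most $\ell$, followed by a possibly empty sequence of steps. It is \emph{complete} if it has infinitely many steps or if its last step descends to height zero. Lifts of admissible paths always start at $[g_0]_{(0,t_0)}$. The endpoints of lifts of compact admissible paths are called \emph{accessible}.

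An admissible path lies in $B(14)\times(0,1]$. A complete path tends to a point $(y_*,0)$, and we call $y_*$ its \emph{limit}. If one of its steps starts at $(y,t)$, then $|y-y_*|\leq12t/(1-\tau)<13t$. It follows that every point $(y,t)$ on any of its steps satisfies
\begin{equation}\label{cone}
|y-y_*|\leq25t/\tau .
\end{equation}
Moreover, a slab $\Rn\times[\rho,2\rho]$ meets at most two steps. So the hyperbolic length of the steps within such a slab is bounded by an absolute constant.
\end{nonsec}

The next lemma is an exceptional set estimate in the spirit of Beurling's theorem on radial limits. It is the only place in the proof of the proposition where quasiconformality is used.

\begin{lemma}\label{regular}
For a suitable $c_0=c_0(n)$ the following holds. For every $\eta>0$ there is a countable family $\A$ of open balls with $\sum_{B\in\A}r(B)^s<\eta$ such that every lift of a complete path whose limit lies outside $\bigcup\A$ is regular.
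\end{lemma}

\begin{proof}
Put $\alpha=K^{1/(1-n)}$ and $c_0=s\kappa$, where $\kappa=\kappa(n)\in(0,1)$ is chosen at the end. Apply the definition of $d$-null ends to $F=g_0(\cB(t_0))$. We obtain disjoint open sets $V_i$ with $M\setminus\bigcup V_i$ compact, numbers $L_i$ with $6^s\sum e^{-dL_i}<\eta$, and locally Lipschitz functions $u_i$ with
$$
u_i|F=0,\qquad u_i|V_i=L_i,\qquad \int_M|\nabla u_i|^n\leq\omega L_i .
$$
We may require that all $L_i$ exceed any prescribed number.

Define measures on $\Rn$ by $\nu_i(S)=\int_{f^{-1}(S)}|\nabla u_i|^n$, and put $r_i=e^{-\kappa\alpha L_i}$, so that $r_i^s=e^{-dL_i}$. Consider the condition
\begin{equation}\label{growth}
\nu_i(\cB(y,\rho))\leq\omega L_i(\rho/r_i)^s\qquad\text{for all }\rho>0 .
\end{equation}
Since $\nu_i(\Rn)\leq\omega L_i$, the $5r$-covering theorem shows that the points $y$ violating \eqref{growth} are covered by open balls $B$ with $\sum r(B)^s\leq6^sr_i^s$. Let $\A$ consist of these balls for all $i$.

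Suppose that a complete path with limit $y_*\notin\bigcup\A$ has a lift which is not regular. Divide the path into arcs of hyperbolic length $1/200$ by points $b_j=(y_j,t_j)$, $j\geq0$. Represent the lift at $b_j$ by a section $g_j$, using the given section $g_0$ for $j=0$. On the arc from $b_j$ to $b_{j+1}$ we have $|y-y_j|<t_j/100$ and $|t-t_j|<t_j/100$, so all the balls $B(y,t)$ contain $B_j=B(y_j,0.9t_j)$.

Each sheet of the lifted arc determines an equivalence class of sections in $B_j$. This class is locally constant along the arc, so $g_j$ and $g_{j+1}$ are equivalent in $B_j$. By Lemma \ref{agree} there is a finite union $Z_j$ of disjoint closed balls, of total radius less than $3\theta t_j$, such that
\begin{equation}\label{match}
g_j=g_{j+1}\quad\text{on the connected set }G_j=B_j\setminus Z_j .
\end{equation}

\emph{The sets $g_j(G_j)$ eventually leave every compact subset of $M$.} Otherwise, along a subsequence, $g_j(z_j)\to x\in M$ with $z_j\in G_j$. Since $f^{-1}(\cB(15))$ is closed, $x\in W$ and $f(x)=y_*$. Let $\psi$ be a section near $y_*$ with $\psi(y_*)=x$. For large $j$ in the subsequence, $g_j(z_j)=\psi(z_j)$, hence $g_j=\psi$ on $G_j$, and hence $[g_j]_{b_j}=[\psi]_{b_j}$. By uniqueness of lifts the lift is regular, contrary to our assumption.

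Next consider the spheres with center $y_j+(-1)^jt_je_1/5$ and radius in $(0.3t_j,0.5t_j)$ which miss both $Z_j$ and $\cB(y_*,t_j/20)$. They lie in $G_j$, and their radii form an open set of measure greater than $0.09t_j$. Any such sphere for $j$ meets any such sphere for $j+1$. Indeed, the distance between their centers lies in $(0.38t_j,0.42t_j)$, and thus between the difference and the sum of their radii.

In particular, by \eqref{match}, consecutive sets $g_j(G_j)$ intersect. They are connected and eventually lie in $\bigcup V_i$, so they eventually lie in one set $V_i$. Fix this $i$ and write $u,\nu,L,r$ for $u_i,\nu_i,L_i,r_i$.

From now on $C$ denotes constants depending only on $n$. By \eqref{energy} and \eqref{gehring}, one of the above spheres $\Sigma_j$ satisfies
$$
\osc_{\Sigma_j}(u\circ g_j)\leq C\big(K\nu(R_j)\big)^{1/n},\qquad R_j=B_j\setminus\cB(y_*,t_j/20).
$$
Consecutive sets $g_j(\Sigma_j)$ intersect. Also $u=0$ on the first of them and $u=L$ on all but finitely many. Therefore
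\begin{equation}\label{chain}
L\leq CK^{1/n}\sum_j\nu(R_j)^{1/n}.
\end{equation}

The points $b_j$ on the initial path contribute at most $C\ell L^{1/n}$ to the sum. To estimate the rest, put
$a_k=\nu(\{z:2^{-k-1}<|z-y_*|\leq2^{-k}\})$, and note that $a_k=0$ for $k<-6$. By \eqref{cone} and the length bound in \ref{paths}, each remaining $R_j$ meets a bounded number of these dyadic annuli, and each annulus meets a bounded number of them. Their contribution is thus at most $C\sum a_k^{1/n}$.

Let $k_0=\lceil\log_2(1/r)\rceil$. H\"older's inequality for $k<k_0$, and \eqref{growth} at $y_*$ for $k\geq k_0$, give
$$
\sum_ka_k^{1/n}\leq(\omega L)^{1/n}\Big((k_0+6)^{1-1/n}+\sum_{k\geq0}2^{-ks/n}\Big).
$$
Since $\log(1/r)=\kappa\alpha L$ and $K\alpha^{n-1}=1$, inequality \eqref{chain} becomes
$$
L\leq C_1\kappa^{1-1/n}L+C_1\ell\,(KL)^{1/n},\qquad C_1=C_1(n).
$$
Choose $\kappa$ with $C_1\kappa^{1-1/n}\leq1/2$. Then $L$ is bounded in terms of $n$, $K$ and $\ell$. This is a contradiction if all $L_i$ were taken larger than that bound.
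\end{proof}

Fix such a family $\A$ with $\eta<t_0^s/2$, and put
$$
m(S)=2\sum\{r(B)^s:B\in\A,\ B\cap S\neq\emptyset\}.
$$
We call a point $(y,t)\in\mathbb H$, and any sheet over it, \emph{light} if $m(\cB(y,20t))<t^s$, and \emph{heavy} otherwise. If $y\in\bigcup\A$, then $(y,t)$ is heavy for all small $t$.

\begin{lemma}\label{descent}
Every accessible light state is free.
\end{lemma}

\begin{proof}
It suffices to prove the following claim.

\smallskip
\emph{Let $\xi$ be an accessible light state over $(y,t)$. If no step from $(y,t)$ has a lift from $\xi$ to a light critical state, then $\xi$ is free.}
\smallskip

Indeed, given one accessible light critical state, the claim yields a lifted complete path whose steps end at light critical states, over points $(y_k,t_k)$ with $t_k\to0$. Its limit $y_*$ lies in every $\cB(y_k,20t_k)$. A ball $B\in\A$ containing $y_*$ would satisfy $2r(B)^s<t_k^s$ for all $k$, so there is none. By Lemma \ref{regular} the lift is regular. But then its states over $(y_k,t_k)$ are free for large $k$, a contradiction.

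To prove the claim, represent $\xi$ by $g$ with $\Delta(g;y,t)<\theta^2t$.

\emph{The heavy points.} Let $\A'$ consist of the balls of $\A$ that meet $\cB(y,20t)$. Then $2\sum_{\A'}r(B)^s<t^s$, so all of them have radius less than $\tau t$. Suppose that $z_1,z_2\in\cB(y,12t)$ and that both points $(z_i,\tau t)$ are heavy. Then $|z_1-z_2|<50\tau t$. For otherwise no ball of $\A'$ would meet both balls $\cB(z_i,20\tau t)$, and we would have $m(\cB(y,20t))\geq2(\tau t)^s=t^s$.

If $(a,\tau t)$ is heavy for some $a\in\cB(y,4t)$, put $V=\cB(a,8t)\setminus B(a,50\tau t)$. Otherwise put $a=y$ and $V=\cB(a,4t)\setminus B(a,50\tau t)$. In both cases $V\subset\cB(y,12t)$, all points of $V\times\{\tau t\}$ are light, and
\begin{equation}\label{shell}
\cB(y,3t)\setminus\cB(a,50\tau t)\subset\operatorname{int}V .
\end{equation}

Let $H$ be the set of $z\in V$ for which $(z,\rho)$ is heavy for some $\rho\leq\tau t$. Apply Lemma \ref{cartan} to $\A'$ with $b=2$, $q=s$, $P=20$ and $\rho_0=\tau t$. Since $(\tau t)^{1-s}t^s=2\tau t$, we have $\sum_{\A'}r(B)\leq\tau t$ and $\sum\rho_k\leq2\tau t$. So $H$ is covered by open balls of total radius at most $700\tau t$. Consequently
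\begin{equation}\label{small}
H\cup\cB(a,50\tau t)\ \text{ has an open ball cover of total radius }\leq800\tau t<\theta^2t/2 .
\end{equation}

\emph{A point of descent.} Adding a cover of $\cB(y,t)\setminus\Omega_g$ to the cover in \eqref{small}, we obtain a family $\mathcal Z$ of open balls of total radius less than $2\theta^2t$. There is $z_0\in B(y,t/2)$ such that
\begin{equation}\label{point}
\sum\{r(B):B\in\mathcal Z,\ B\cap\cB(z_0,\rho)\neq\emptyset\}<\theta^2\rho
\qquad\text{for }0<\rho\leq\theta t .
\end{equation}
To see this, apply Lemma \ref{cartan} with $b=\theta^{-2}$, $q=P=1$ and $\rho_0=\theta t$. It shows that the volume of the set where \eqref{point} fails, divided by the volume of $B(y,t)$, is at most
$(6\theta^2)^n+32(16\theta)^{n-1}<2^{-n}$.

By \eqref{point}, $z_0$ lies in no ball of $\mathcal Z$. Hence $z_0\in\Omega_g\cap\operatorname{int}V$. For $\rho\leq\theta t$, \eqref{point} gives $\Delta(g;z_0,\rho)<\theta^2\rho$. Also $g$ is good at every $(z,\rho)$ with $\rho\geq\theta t$ and $B(z,\rho)\subset B(y,t)$. Thus $g$ lifts the segment from $(y,t)$ to $(z_0,t/2)$ and the whole vertical ray below it, and it defines a state over $(z_0,\tau t)$.

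\emph{Continuation over the shell.} From $(z_0,\tau t)$ move in $V\times\{\tau t\}$, first along the ray from $a$ through $z_0$, and then along a meridian of the sphere about $a$ that has been reached. Together with the path from $(y,t)$ to $(z_0,\tau t)$, every such path is a step ending at a light point. By Lemma \ref{continue}(a) and the hypothesis of the claim, these horizontal paths lift to paths of states.

The spheres have dimension $n-1\geq2$. Hence, by \ref{lifting}, the endpoint of the lift depends only on the endpoint $z\in V$ of the path, and depends on it continuously. Call it $\sigma(z)$. This is where the assumption $n\geq3$ is essential.

\emph{The new section.} Let $z\in\operatorname{int}V\setminus H$. The vertical ray below $(z,\tau t)$ consists of light points, so it lifts from $\sigma(z)$, again by Lemma \ref{continue}(a) and the hypothesis. As $\xi$ is accessible, we get a lift of a complete path with limit $z\notin\bigcup\A$. By Lemma \ref{regular} it is regular.

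Lemma \ref{continue}(b) now gives a section $g'$ with $\Omega_{g'}\supset\operatorname{int}V\setminus H$ and $g'(z_0)=g(z_0)$. By \eqref{shell} and \eqref{small}, $g'$ satisfies \eqref{free}.

It remains to show that $g'$ represents $\xi$. Finitely many balls of $\mathcal Z$ cover $\cB(y,t)\setminus(\Omega_g\cap\Omega_{g'})$. Merge them. If $z_0$ lay in a merged ball, of radius $r<2\theta^2t$, then balls of $\mathcal Z$ of total radius $r$ would meet $\cB(z_0,2r)$, contrary to \eqref{point}. Since $g'(z_0)=g(z_0)$, Lemma \ref{agree} shows that $g'$ and $g$ are equivalent in $B(y,t)$. This proves the claim.
\end{proof}

\begin{nonsec}{\bf Proof of Proposition \ref{key}.}
We have $m(\Rn)<2\eta<t_0^s$, so the vertical segment from $(0,t_0)$ to $(0,1)$ is light. By Lemmas \ref{continue}(a) and \ref{descent}, it has a lift ending at a free state. A representative satisfying \eqref{free} lifts the horizontal segments from $(0,1)$ to $(z,1)$, $z\in B(1)$, and these lifts end at states $\sigma(z)$ depending continuously on $z$.

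Let $g$ be the section given by Lemma \ref{continue}(b) for this $\sigma$. Then $g(0)=p$. By uniqueness of lifts, $g$ does not depend on $\A$.

Suppose that $z\in B(1)$ and that $(z,\rho)$ is light for all $\rho\leq1$. The path from $(0,t_0)$ through $(0,1)$ and $(z,1)$ down to $(z,\rho)$ is admissible for every $\rho\leq1$. It is an initial path if $\rho\geq\tau$, and otherwise its last segment is a step. By Lemmas \ref{continue}(a), \ref{descent} and \ref{regular}, the ray below $(z,1)$ has a regular lift, so $z\in\Omega_g$.

Lemma \ref{cartan} and the inequality $\sum\rho_k\leq(\sum\rho_k^s)^{1/s}$ now show that $B(1)\setminus\Omega_g$ is covered by balls of total radius at most $380(2\eta)^{1/s}$. Letting $\eta\to0$ finishes the proof. \hfill$\Box$
\end{nonsec}

We prove Theorems \ref{main} and \ref{manifold} with $c=c_0/2$. Note that $d$-null ends are also $d'$-null for every $d'\geq d$.

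\begin{nonsec}{\bf Proof of Theorem \ref{main}.}
Let $f:U\setminus E\to\Sn$ be a $K$-quasiconformal immersion. Since $\Ha^1(E)=0$, each point of $E$ is the center of a ball $B$ with $\cB\subset U$ and $\partial B\cap E=\emptyset$. It suffices to extend $f$ over the compact set $E_0=E\cap B$, since extensions are unique.

The manifold $M=\Sn\setminus E_0$ has $d$-null ends. Indeed, cover $E_0$ by finitely many open balls meeting $E_0$, with $\sum r_i^d$ arbitrarily small. As $d\leq1$, merging does not increase this sum, so we may take the balls $B(x_i,r_i)$ disjoint. Put $V_i=B(x_i,r_i)\setminus E_0$. For a given compact $F\subset M$ there is $\delta>0$ such that $\operatorname{mod}(F,V_i)\geq\log(\delta/r_i)$ whenever $r_i$ is small. This gives the required estimate.

Let $D(y,r)$ denote balls in the spherical metric. Choose $\rho_1\in(0,1)$ such that through each $q\in\partial B$ there is a section over $D(f(q),2\rho_1)$. For $p\in\cB\setminus E$, let $W$ be the component of $f^{-1}(D(f(p),\rho_1))$ containing $p$.

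If $W$ meets $\partial B$, then $W$ is the image of a section over $D(f(p),\rho_1)$, because such an image is open and closed in the preimage. Otherwise $W\subset B$. In that case we apply Proposition \ref{key}, after a M\"obius transformation taking $D(f(p),\rho_1)$ to $B(20)$ and $f(p)$ to $0$, and we extend the resulting section as in \ref{sections}.

In both cases we obtain a $K$-quasiconformal embedding $g_p:D(f(p),\rho)\to U$ with $g_p(f(p))=p$, where $\rho>0$ is independent of $p$. By continuity, $g_p^{-1}=f$ wherever both are defined. Since $U\setminus E$ is dense, the mappings $g_p^{-1}$ extend $f$ to a $K$-quasiconformal immersion of an open set $U'$ with $U\setminus E\subset U'\subset U$. We denote the extension by $f$ too.

Through every $q\in\cB\cap U'$ there is a section $\psi_q$ over $D(f(q),\rho/2)$. To obtain it, restrict $g_p$, where $p\in\cB\setminus E$ lies in the image of a small local section through $q$.

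We claim that $\cB\subset U'$. Put $F_0=\partial B$. Given a compact set $F_k\subset\cB\cap U'$, cover it by finitely many sets $\psi_q(D(f(q),\rho/8))$, and let $F_{k+1}$ be the union of the corresponding compact sets $\psi_q(\overline D(f(q),\rho/4))\cap\cB$. Then $F_k$ contains the endpoint of every path in $\cB\cap U'$ which starts on $\partial B$ and whose image has spherical length at most $k\rho/8$.

If $\cB\not\subset U'$, then $\cB\cap U'$ is not compact. So it contains a point $p\notin F_k$, where $k>8\pi/\rho$. A lift from $p$ of a meridian issuing from $f(p)$ cannot reach $\partial B$, and hence the sections $\psi_q$ continue it to the end. By \ref{lifting} we get a section over all of $\Sn$. This embeds $\Sn$ in $\Rn$, which is impossible. Thus $E$ is $K$-removable.

For the second statement we may assume that $\infty\notin E$. The extension is a local homeomorphism of $\Sn$ to itself, hence a covering, and hence a homeomorphism. \hfill$\Box$
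\end{nonsec}

\begin{nonsec}{\bf Proof of Theorem \ref{manifold}.}
An \emph{almost section} over an open set $O\subset N$ is a section defined outside a relatively closed subset of $O$ of zero length. We identify two almost sections if they agree wherever both are defined. For connected $O$ this happens as soon as they agree at one point. Let $\widehat M\to N$ be the space of germs of almost sections. Local inverses of $f$ embed $M$ in $\widehat M$.

Each point of $N$ has a $2$-quasiconformal chart $\varphi$ onto $B(21)$ that sends it to $0$. Let $O=\varphi^{-1}(B(1/2))$ and $p\in f^{-1}(O)$. Apply Proposition \ref{key} to $\varphi\circ f-\varphi(f(p))$, restricted to the preimage of $B(20)$. This is allowed since $d\leq c_0(2K)^{1/(1-n)}$. We get an almost section over $O$ through $p$.

Consequently every germ at a point of $O$ extends to exactly one almost section over $O$. Thus $\widehat M\to N$ is a covering. As $N$ is simply connected, the component of $\widehat M$ containing $M$ projects bijectively onto $N$. Hence $f$ is injective, and $f(M)$ contains each set $O$ up to a set of zero length. \hfill$\Box$
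\end{nonsec}

We turn to sharpness. Nonremovable Cantor sets of small dimension for bounded quasiregular mappings in $\R^3$, with branching allowed, were found by Rickman \cite{ri2}. To avoid branching we use corrugations of the kind familiar from the $h$-principle \cite{em}.

A \emph{cell} is the image of $\cB(1)$ under a diffeomorphism of $\Rn$. \emph{Periodic} means $\Z^n$-periodic. A \emph{periodic system} is a $\Z^n$-invariant family of pairwise disjoint cells with finitely many orbits.

\begin{lemma}\label{corrugation}
For every $\varepsilon>0$ there are a smooth periodic mapping $w:\Rn\to\Rn$ and a periodic system $\mathcal Q$ whose interiors cover $\{|Dw-I|\geq\varepsilon\}$.
\end{lemma}

\begin{proof}
First fix $i$ and write $x=(t,y)$, where $t=x_i$ and $y\in\R^{n-1}$. Take a finite smooth periodic partition of unity $\{\beta_j\}$ on $\R^{n-1}$, with $\beta_j$ supported in the integer translates of an open ball of radius $1/4$. Take disjoint closed intervals $J_j\subset(0,1)$ and smooth functions $h_j$ such that $h_j(t+1)=h_j(t)+1$ and $h_j'$ is supported in $\operatorname{int}J_j+\Z$. For a large integer $k$ put
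$$
w_i(t,y)=\sum_j\beta_j(y)\big(t-h_j(kt)/k\big).
$$
Then $|\nabla_yw_i|=O(1/k)$, and $\partial_tw_i-1$ is supported in the interiors of a periodic family of disjoint compact convex cylinders. After rounding off the cylinders, we get a periodic system whose interiors cover $X_i=\{|\nabla w_i-e_i|\geq\varepsilon/n\}$.

We combine these systems by induction. Suppose that the interiors of $\mathcal Q$ cover $X_1\cup\dots\cup X_{i-1}$ and those of $\mathcal P$ cover $X_i$. Let $\delta>0$ be the distance from $X_i$ to the complement of the latter interiors. Replacing $w_j(x)$ by $w_j(kx)/k$ for all $j<i$, with $k$ a large integer, we may assume that the cells of $\mathcal Q$ have diameter less than $\delta/2$.

Enlarge these cells slightly, keeping them disjoint. There is a diffeomorphism $\Psi$, commuting with $\Z^n$ and supported in the enlarged cells, which shrinks each $Q\in\mathcal Q$ off the boundaries of all $P\in\mathcal P$. It moves points by less than $\delta$, so the interiors of the cells $\Psi^{-1}(P)$ cover $X_i$. Each $Q\in\mathcal Q$ either lies in one of these interiors or misses all these cells. The cells $\Psi^{-1}(P)$, together with the cells $Q$ of the second kind, form the next system. Finally put $w=(w_1,\dots,w_n)$.
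\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{sharp}.}
All choices before the last part of the proof depend only on $n$.

\emph{A non-injective immersion.} Take $w$ and $\mathcal Q$ from Lemma \ref{corrugation} with $\varepsilon=1/8$. Let $\chi:\Rn\to[0,1]$ be smooth and periodic, equal to $1$ on $\{|Dw-I|\geq\varepsilon\}$, and with support $X$ in the interiors of the cells. Fix $b\geq\|Dw-I\|_\infty/\varepsilon$. For an integer $q\geq2b$ put
$$
F(x)=\sum_{k\geq0}q^{-k}a_k(x)w(q^kx),\qquad a_k(x)=b^k\prod_{0\leq j<k}\chi(q^jx).
$$
Then $|F|\leq2\|w\|_\infty$ and $F(x)=w(x)+(b/q)\chi(x)F(qx)$. Choose $q$ so large that
$$
G(x)=Dw(x)+(b/q)F(qx)\otimes\nabla\chi(x)
$$
satisfies $|G-Dw|\leq\varepsilon$. We also require that, for $Q,Q'\in\mathcal Q$, the cell $q^{-1}Q'$ lies in $\operatorname{int}Q$ whenever it meets $X\cap Q$.

Let $Y=\{x:q^kx\in X\text{ for all }k\geq0\}$. Outside $Y$ the series is locally finite. So $F$ is smooth there, and the functional equation gives $DF(x)=\sum_ka_k(x)G(q^kx)$. Put $a=\sum a_k\geq1$. If $|Dw(q^kx)-I|\geq\varepsilon$, then $a_k=a_{k+1}/b$. The sum of these coefficients $a_k$ is therefore at most $a/b$, and
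$$
|DF-aI|\leq2\varepsilon a+\|Dw-I\|_\infty\,a/b\leq3\varepsilon a\qquad\text{outside }Y.
$$

Let $\phi:\Rn\to\Rn$ be smooth, with $\phi(0)=5e_1$ and $\phi=\mathrm{id}$ outside $B(1)$. Let $\zeta\geq0$ be smooth, equal to $1$ on $\cB(1)$ and supported in $B(2)$. Fix $\Lambda\geq\|D\phi-I\|_\infty/\varepsilon$, and for small $\delta>0$ put
$$
f_0(x)=\phi(x)+\Lambda\delta\,\zeta(x)F(x/\delta),\qquad S=\delta Y\cap\operatorname{supp}\zeta .
$$
Outside $\operatorname{supp}\zeta$ the mapping $f_0$ is the identity. On $\operatorname{supp}\zeta\setminus S$, with $a=a(x/\delta)$, we have
$$
|Df_0-(1+\Lambda\zeta a)I|\leq\varepsilon\Lambda\zeta+3\varepsilon\Lambda\zeta a+\varepsilon\leq\tfrac12(1+\Lambda\zeta a).
$$
So $f_0$ is a $3^{n-1}$-quasiconformal immersion of $\Sn\setminus S$. The set $S$ is nowhere dense, since it is covered by finitely many disjoint cells of arbitrarily small diameter. If $x\notin S$ is close to $0$, then $|f_0(x)|>2$, and the distinct points $x$ and $f_0(x)$ have the same image.

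\emph{Moving $S$ into a line.} The cells $\delta Q$ that meet $S$ form generation $0$. The children of a cell $tQ$ are the cells $tq^{-1}Q'$ that meet $t(X\cap Q)$. They are disjoint and lie in the interior of $tQ$, and each generation covers $S$. Up to translation and dilation there are only finitely many configurations of a cell with its children.

Let $J\geq2$ bound both the number of children and the size of generation $0$. Choose disjoint balls $\cB(z_i,2r)\subset B(1)$, $1\leq i\leq J$, with centers on the $x_1$-axis, and put $T_i(x)=z_i+rx$. Let $E(r)$ be the attractor of these similarities.

For each cell $P$ choose a sense-preserving diffeomorphism $\psi_P$ of $\Rn$ with $\psi_P(P)=\cB(1)$. We use the disk theorem \cite[Chapter 8, \S3]{hi}: two sense-preserving embeddings of a finite disjoint union of closed $n$-balls in a connected oriented $n$-manifold differ by a compactly supported diffeomorphism. It gives a diffeomorphism $\Psi_P$ which equals $\psi_P$ outside a compact subset of $\operatorname{int}P$ and equals $T_i\circ\psi_{P_i}$ on the $i$th child $P_i$. We make all these choices compatibly with the translations and dilations, so that they are finite in number.

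In the same way, let $h_0$ be a compactly supported diffeomorphism equal to $T_i\circ\psi_{P_i}$ on the $i$th cell $P_i$ of generation $0$. Suppose that on each cell $P$ of generation $k$ we have $h_k=T\circ\psi_P$, where $T$ is a composition of $k+1$ of the maps $T_i$. Put $h_{k+1}=T\circ\Psi_P$ on each such $P$, and $h_{k+1}=h_k$ elsewhere. The diffeomorphisms $h_k$ have uniformly bounded dilatation. They converge uniformly to a quasiconformal homeomorphism $h$ with $h(S)\subset E(r)$.

\emph{Reducing the dimension.} For $\beta\geq1$ put $r'=2^{1-\beta}r$ and $T_i'(x)=z_i+r'x$. Let $H_0$ be the identity outside the balls $B(z_i,2r)$, the radial stretching
$$
x\mapsto z_i+(x-z_i)\big(|x-z_i|/(2r)\big)^{\beta-1}\qquad\text{for }r\leq|x-z_i|\leq2r,
$$
and $T_i'\circ T_i^{-1}$ on $B(z_i,r)$. Put $H_{k+1}=T_i'\circ H_k\circ T_i^{-1}$ on each $B(z_i,r)$ and $H_{k+1}=H_0$ elsewhere. These mappings are $\beta^{n-1}$-quasiconformal. They converge to a $\beta^{n-1}$-quasiconformal homeomorphism $H$ taking $E(r)$ onto $E=E(r')$. The set $E$ lies on the $x_1$-axis, and
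$$
\dim_HE\leq\frac{\log J}{\log(1/r')}\leq\frac{\log_2J}{\beta}.
$$

The mapping $f=f_0\circ h^{-1}\circ H^{-1}$ is a non-injective $K_0\beta^{n-1}$-quasiconformal immersion outside $H(h(S))\subset E$, where $K_0=K_0(n)$. Since it is open there and $E$ is nowhere dense, it is also non-injective on $\Sn\setminus E$. Taking $\beta=(K/K_0)^{1/(n-1)}$ proves the theorem. \hfill$\Box$
\end{nonsec}

\end{document}
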